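\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\reg}{\mathrm{reg}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{quest}[theo]{Question}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\begin{document}
\title{Topological splitting of Fano manifolds}
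\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fano manifold which is homotopy equivalent to a product of two spaces is biholomorphic to a product of two Fano manifolds with the homotopy types of these spaces. There is no restriction on the dimension or on the extremal contractions. As applications, homotopy types of Fano manifolds satisfy unique factorization and cancellation, and Q. Li's theorem on deformations of products of Fano manifolds holds with homotopy equivalence in place of deformation.

J. A. Wi\'sniewski's comparison of the hard Lefschetz theorem with the fiber-locus inequality reduces the problem to semismall Mori contractions. We show that a largest exceptional component of such a contraction has local self-intersection $\pm1$, while the Hodge--Riemann relations force a larger absolute value if the contracted ray involves both factors.
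\end{abstract}
\maketitle

\section{Introduction: main results and corollaries}
Let $X$ be a complex Fano manifold, that is, a projective manifold with $-K_X$ ample. Equivalently, $X$ is a compact complex manifold admitting a K\"ahler metric of positive Ricci curvature.

D. Gromoll--J. Wolf \cite{GW71} and H. B. Lawson--S.-T. Yau \cite{LY72} prove that a closed nonpositively curved manifold with centerless fundamental group splits isometrically whenever its homotopy type splits. For Fano manifolds, Q. Li \cite{Li18} proves that being a product is preserved in connected smooth families of Fano manifolds. This suggests the following question.

\begin{quest}\label{question}
If a Fano manifold is topologically a product, is it holomorphically a product?
\end{quest}

Two surfaces show that there is little room in the hypotheses. The Hirzebruch surface $\mathbb F_2$ is diffeomorphic to $S^2\times S^2$ and has nef and big anticanonical bundle. The surface $\mathbb F_1$ is Fano and has the rational cohomology ring of $S^2\times S^2$. Neither is a product.

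\subsection{Splitting of Fano manifolds}
We answer Question \ref{question} in every dimension.

\begin{theo}[=Theorem \ref{splitting}]\label{main1}
Let $X$ be a Fano manifold which is homotopy equivalent to $M_1\times M_2$, where $M_1,M_2$ are CW complexes. Then $X\cong X_1\times X_2$, where $X_i$ is a Fano manifold homotopy equivalent to $M_i$.
\end{theo}

Here a point counts as a Fano manifold. A Fano manifold of positive dimension is called \emph{indecomposable} if it is not a product of two varieties of positive dimension.

\begin{coro}[=Corollary \ref{factorization}]
The homotopy type of a Fano manifold determines the homotopy types of its indecomposable factors, with multiplicities. In particular, if $X,X',Z$ are Fano manifolds and $X\times Z$ is homotopy equivalent to $X'\times Z$, then $X$ is homotopy equivalent to $X'$.
\end{coro}

Such cancellation fails for general simply connected closed manifolds, by P. Hilton--J. Roitberg \cite{HR69}. We also extend the Fano case of the theorem of F. Hirzebruch--K. Kodaira \cite{HK57} to products.

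\begin{coro}[=Corollary \ref{projective}]
A Fano manifold homeomorphic to $\PP^{n_1}\times\cdots\times\PP^{n_r}$ is biholomorphic to it.
\end{coro}

\subsection{Extremal rays and the cohomology ring}
By a \emph{cohomological decomposition} of $X$ we mean a pair of graded subrings $A_1,A_2$ of $H^*(X,\ZZ)/\mathrm{torsion}$ for which the cup product
$$A_1\otimes_\ZZ A_2\longrightarrow H^*(X,\ZZ)/\mathrm{torsion}$$
is an isomorphism. The main step towards Theorem \ref{main1} is:

\begin{theo}[=Theorem \ref{unmixed}]\label{main2}
Let $X$ be a rationally connected projective manifold with a cohomological decomposition $(A_1,A_2)$. Then every $K_X$-negative extremal ray is orthogonal to $A_1^2$ or to $A_2^2$.
\end{theo}

The proof starts with the method of Wi\'sniewski \cite{Wi91b,Wi98}. A ray contradicting Theorem \ref{main2} would have a supporting divisor satisfying the hard Lefschetz theorem. Its contraction is then semismall and attains equality in the fiber-locus inequality. Such rays are called L-negligible in \cite{Wi98}. When the exceptional locus has codimension at most two, their generic structure is given in \cite[Theorem 3.4]{Wi98}, using Y. Kawamata's theorem on fourfolds \cite{Ka89}. We prove the following numerical statement in any codimension.

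\begin{theo}[=Theorem \ref{unit}]\label{main3}
Let $f:X\to Y$ be the contraction of a $K_X$-negative extremal ray of a rationally connected projective manifold. Assume that the pullback of some ample divisor on $Y$ satisfies the hard Lefschetz theorem. Let $E$ be a component of the exceptional locus of minimal codimension $j$, and $P$ a component of a general fiber of $E\to f(E)$. Then $\dim P=j$ and
$$E\cdot P=(-1)^j.$$
\end{theo}

On the other hand, the Hodge--Riemann relations give $(-1)^jE\cdot P\ge j+1$ for a ray involving both factors. The proof of Theorem \ref{main3} counts rational curves on the flip of $f$. Besides published results, it uses one theorem from a recent preprint of Z. Xu \cite{Xu26}, stated below as Theorem \ref{free}.

The homotopy type, as opposed to the cohomology ring, enters only in showing that a finite morphism $X\to X_1\times X_2$ has degree one. The ring suffices when it is generated in degree two (Corollary \ref{degreetwo}). We do not know whether it always does.

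\section{Preliminaries: Lefschetz classes, rational curves and singularities}
All varieties are defined over $\mathbb C$. A rationally connected projective manifold $X$ is simply connected and satisfies $\operatorname{Pic}(X)=H^2(X,\ZZ)$. Fano manifolds are rationally connected. We refer to \cite{Ko96} for rational curves and to \cite{KM98} for the minimal model program.

\subsection{Lefschetz classes in a tensor product}\label{tensor}
Let $X$ be a rationally connected projective manifold of dimension $n$. A class $H\in H^2(X,\RR)$ is \emph{Lefschetz} if multiplication by $H^k$ is an isomorphism $H^{n-k}(X,\RR)\to H^{n+k}(X,\RR)$ for all $k\geq0$. This is a Zariski open condition. It is equivalent to the existence of an operator $\Lambda_H$, necessarily unique, which forms an $\mathfrak{sl}_2$-triple with multiplication by $H$ and the grading operator; see \cite{LL97}.

Let $(A_1,A_2)$ be a cohomological decomposition. As $b_1(X)=0$, we have $H^2(X,\ZZ)=A_1^2\oplus A_2^2$. Expanding the $n$-th power of an ample class shows that the top degree of $A_i$ is an even number $2n_i$, with $n_1+n_2=n$. Elements of $A_1^a\otimes A_2^b\otimes\RR$ are said to have \emph{bidegree} $(a,b)$. We write real classes of degree two as $x+y$, with $x$ of bidegree $(2,0)$ and $y$ of bidegree $(0,2)$.

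\begin{lemm}\label{lefschetz}
If $x+y$ is Lefschetz, then so is $sx+ty$ for all real $s,t\neq0$. Moreover, the bigrading is compatible with the Hodge decomposition.
\end{lemm}
\begin{proof}
Decompose $A_1\otimes\RR$ and $A_2\otimes\RR$ into graded Jordan strings for $x$ and $y$. By the Clebsch--Gordan rule, the tensor product of strings centered in degrees $c_1$ and $c_2$ is a sum of strings centered in degree $c_1+c_2$. Thus $c_1+c_2=n$ for every pair of strings. Since $x^{n_1}y^{n_2}\ne0$, the strings starting at $1$ have centers $n_1$ and $n_2$. So all strings of $A_i\otimes\RR$ have center $n_i$. Hence $x$ and $y$ belong to commuting $\mathfrak{sl}_2$-triples $(x,h_1,\Lambda_x)$ and $(y,h_2,\Lambda_y)$, where $h_1,h_2$ act in bidegree $(a,b)$ by $a-n_1$ and $b-n_2$. This proves the first assertion.

The Lefschetz classes $x\pm y$ have Hodge type $(1,1)$. By uniqueness, $\Lambda_{x\pm y}=\Lambda_x\pm\Lambda_y$ have type $(-1,-1)$. Therefore $h_1=[x,\Lambda_x]$ has type $(0,0)$, and so does $h_2$.
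\end{proof}

Compare C. Voisin \cite{Vo08} for Hodge structures on tensor factors of cohomology algebras.

\begin{lemm}\label{hodge}
Let $H$ be a nef Lefschetz class and $2j\le n$. There is a positive definite symmetric form $Q$ on $H^{j,j}(X,\RR)$ such that classes of different bidegrees are orthogonal, and
$$Q(\alpha,\gamma)=(-1)^j\int_X\alpha\,\gamma\,H^{n-2j}\qquad\text{whenever }\gamma\, H^{n-2j+1}=0.$$
\end{lemm}
\begin{proof}
Let $w=\exp(-\Lambda_H)\exp(H)\exp(-\Lambda_H)$ be the Weyl operator, and put
$$Q(\alpha,\gamma)=(-1)^j(n-2j)!\int_X\alpha\cdot w\gamma .$$
If $u$ is primitive of degree $n-m$, then $w(H^ru/r!)=(-1)^rH^{m-r}u/(m-r)!$. This gives the displayed formula. For ample $H$, it also shows that $Q$ is symmetric and positive definite, by the Hodge--Riemann relations. The form $Q$ is nondegenerate for every Lefschetz class and varies continuously with that class. So it is still positive definite when $H$ is nef and Lefschetz.

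Write $H=x+y$. Then $w$ is the product of the Weyl operators of the two triples in the proof of Lemma \ref{lefschetz}. It therefore sends bidegree $(a,b)$ to bidegree $(2n_1-a,2n_2-b)$, which proves the orthogonality.
\end{proof}

\subsection{Rational curves}
A nonconstant map $h:\PP^1\to W$ to a smooth variety is \emph{free} if $h^*T_W$ is globally generated. We use the following facts from \cite[II.3]{Ko96}. The general member of a family of rational curves covering $W$ is free, and the nonfree curves lie in a countable union of proper closed subsets. A free curve $C$ has $-K_W\cdot C\ge2$. Up to reparametrization, its deformations have dimension $-K_W\cdot C+\dim W-3$. A general deformation avoids any given closed subset of codimension at least two and meets any given reduced divisor transversally.

\begin{theo}[Fiber-locus inequality, \cite{Io86,Wi91a}, {\cite[IV.2.6]{Ko96}}]\label{IW}
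Let $X$ be a projective manifold of dimension $n$. Consider an irreducible component of the space of rational curves on $X$, of anticanonical degree $d$. Suppose that its members through a point $e$ form a nonempty proper family. If $\operatorname{Locus}$ and $\operatorname{Locus}_e$ denote the sets swept out by all members and by those through $e$, then
$$\dim\operatorname{Locus}+\dim\operatorname{Locus}_e\ge n+d-1.$$
\end{theo}

\begin{theo}[{\cite[Theorem 1.1]{Xu26}}]\label{free}
The smooth locus of a klt Fano variety of positive dimension contains a free rational curve.
\end{theo}

\subsection{Log discrepancies and Koll\'ar components}\label{kollar}
Denote by $a_V(G)$ the log discrepancy of a prime divisor $G$ over a normal $\QQ$-Gorenstein variety $V$. If $V$ is smooth at the generic point of the center $Z$ of $G$, then $a_V(G)$ is an integer at least $\codim Z$. Equality holds only for the valuation $\ord_Z$, given by the order of vanishing along $Z$.

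Let $v$ be a closed point of a klt variety $V$ of dimension at least two. By C. Xu \cite[Lemma 1]{Xu14}, there is a projective birational morphism $\mu:V'\to V$, an isomorphism over $V\setminus\{v\}$, such that $\Theta=\mu^{-1}(v)$ is a prime divisor, $(V',\Theta)$ is plt and $-\Theta$ is $\mu$-ample. We recall the associated deformation to the normal cone; see \cite[Section 2.4]{LX20}. Put $\mathfrak a_i=\mu_*\cO_{V'}(-i\Theta)$ and
$$\cW=\operatorname{Proj}_{V\times\mathbb A^1}\bigoplus_{m\ge0}\Big(\sum_{i=0}^m\mathfrak a_it^{m-i}\cO_{V\times\mathbb A^1}\Big).$$
Then $\cW\to V\times\mathbb A^1$ is an isomorphism away from $(v,0)$. The fiber of $\cW$ over $t=0$ is the reduced divisor $V'\cup T$, with $V'\cap T=\Theta$, where
$$T=\operatorname{Proj}\Big(\bigoplus_{i\ge0}\mathfrak a_i/\mathfrak a_{i+1}\Big)[t]$$
is the projective orbifold cone over $\Theta$. The variety $T$ is klt, $\Theta$ is ample on $T$, and $-K_T\sim_\QQ(a_V(\Theta)+1)\Theta$. Thus $T$ is a klt Fano variety.

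Near a general point of $\Theta$, the space $\cW$ is the ordinary blow-up of $V'\times\mathbb A^1$ along $\Theta\times\{0\}$. Away from $\Theta$, the divisor $T$ is defined by $t=0$. Hence, along the complement of a closed subset of codimension at least two in $T$, the space $\cW$ is smooth and $V'+T$ has simple normal crossings.

Finally, we need Grothendieck's connectedness theorem in the following form.

\begin{theo}[{\cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}}]\label{connected}
Let $\cO$ be an excellent normal local domain of dimension at least three, and $s$ a nonzero nonunit. Then the punctured spectrum of $\cO/(s)$ is connected.
\end{theo}

\section{Semismall contractions and splitting: Proofs of the Main Theorems}
We first prove Theorem \ref{main3}, which does not involve a cohomological decomposition. We then deduce Theorems \ref{main2} and \ref{main1}.

\subsection{Self-intersection for semismall Mori contractions}\label{semismall}
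In this subsection $X$ is a rationally connected projective manifold of dimension $n$, and $f:X\to Y$ contracts a $K_X$-negative extremal ray. We assume that the pullback $H$ of a very ample divisor on $Y$ is Lefschetz. Put $L=-K_X$. Let $E$ be a component of $\Exc(f)$ of minimal codimension $j$, let $S=f(E)$, and let $P$ be a component of a general fiber of $E\to S$.

The next lemma is essentially contained in \cite[Section 3]{Wi98}. We include the short proof.

\begin{lemm}\label{numerics}
Every subvariety $Z\subset X$ satisfies $2\dim Z-\dim f(Z)\le n$. In particular, $f$ is birational. Moreover,
$$\dim S=n-2j,\qquad \dim P=j,\qquad L^j\cdot P=1,$$
and in cohomology $[E]H^{n-2j+1}=0$ and $[E]H^{n-2j}=s[P]$ for some $s>0$.
\end{lemm}
\begin{proof}
If $k=2\dim Z-n>0$, then $[Z]H^k\ne0$ because $H$ is Lefschetz. So $\dim f(Z)\ge k$, which is the first assertion. It gives $\dim P\le j$.

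Take a general point $e\in E$, and let $P$ be the unique component of its fiber through $e$. There is an $f$-contracted rational curve through $e$ \cite{Ka91}. Choose one of minimal $L$-degree $d$. Its deformations through $e$ form a proper family and lie in $P$. An irreducible component of the space of all its deformations sweeps out a subset of $E$. Theorem \ref{IW} gives
$$(n-j)+j\ge\dim\operatorname{Locus}+\dim\operatorname{Locus}_e\ge n+d-1.$$
Hence $d=1$, $\dim P=j$, $\dim S=n-2j$, and $P$ is covered by curves of $L$-degree one through its smooth point $e$.

If $L^j\cdot P>1$, then for $m\gg0$ a nonzero section of $mL|_P$ vanishes at $e$ to order greater than $m$. It vanishes on all these curves, which is absurd. So $L^j\cdot P=1$. The last assertions hold because $\dim S=n-2j$ and the components of general fibers of $E\to S$ belong to one irreducible family.
\end{proof}

Put $B=f(\Exc(f))$ and $Y^\circ=Y\setminus B$. By Lemma \ref{numerics}, $S$ is an irreducible component of $B$, and every component of $\Exc(f)$ dominating $S$ has codimension $j$.

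Assume until Theorem \ref{unit} that $j\ge2$. Then $f$ is small, and its flip $g:V\to Y$ exists by \cite{BCHM10}. The variety $V$ is projective and terminal. Let $\Gamma$ be the normalization of the graph of $X\dashrightarrow V$, with projections $p:\Gamma\to X$ and $q:\Gamma\to V$. We regard $Y^\circ$ as an open subset of $X$, $V$ and $\Gamma$. Write
$$p^*K_X=q^*K_V+N.$$
The $\QQ$-Cartier divisor $-N$ is exceptional and ample over $Y$. By the negativity lemma \cite[Lemma 3.39]{KM98}, $N$ is effective and its support is the whole preimage of $B$. So every prime divisor $G$ over $V$ with center in $g^{-1}(B)$ satisfies
\begin{equation}\label{discrepancy}
a_V(G)=a_X(G)+\ord_G(N)>a_X(G)\ge j.
\end{equation}

We call an irreducible component $\cH$ of the coarse moduli space $\overline M_{0,1}(V,\beta)$ of one-pointed stable maps a \emph{main component} if its general point is a free rational curve in $V_{\reg}$. Its general member then lies in $Y^\circ$. In particular, $K_V\cdot\beta$ is an integer, and
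\begin{equation}\label{dimH}
\dim\cH=-K_V\cdot\beta+n-2.
\end{equation}
Let $\ev:\cH\to V$ be the evaluation map.

\begin{lemm}\label{comb}
Let $v\in g^{-1}(B)$, and let $\Xi$ be a countable union of proper closed subsets of $V$. There are a main component $\cH$ and a stable map $z\in\cH$ such that:
\begin{enumerate}[$(1)$]
\item the marked point, the nodes and the contracted components of $z$ are mapped to $v$;
\item no noncontracted component of $z$ is mapped into $\Xi$.
\end{enumerate}
\end{lemm}
\begin{proof}
Take $V',\Theta,T,\cW$ as in Subsection \ref{kollar}. Enlarge $\Xi$ so that it contains the images of all nonfree rational curves of $V_{\reg}$ and of $V'_{\reg}$. By Theorem \ref{free}, there is a free rational curve $C_0\to T_{\reg}$. After a general deformation, $\cW$ is smooth and $V'+T$ has simple normal crossings along its image. Also, $C_0$ meets $\Theta$ transversally at $k\ge1$ points, with images $v_1,\dots,v_k$. We attach a tooth at each of these points and smooth the resulting comb.

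\emph{Step 1: the teeth.} Choose a formal arc in $V'$ through $v_i$, transversal to $\Theta$ and with generic point in $Y^\circ$. By properness it determines an arc $\alpha$ in $X$. Affine coordinates of $V'$ near $v_i$ are quotients of elements of $\cO_{X,\alpha(0)}$ whose denominators do not vanish identically on $\alpha$. So, for some $m$, every arc in $X$ with the same $m$-jet as $\alpha$ lifts to an arc in $V'$ through $v_i$ transversal to $\Theta$.

Consider the maps $h:\PP^1\to X$ with $h(0)=\alpha(0)$ and $h^*T_X(-m-1)$ ample. Taking the $m$-jet at $0$ is a smooth map on this space. Its image is thus open, and it is stable under rescaling the parameter. The image contains the constant jet: compose a very free curve through $\alpha(0)$ with $\tau\mapsto\tau^{m+2}$. Since rescaling contracts all jets to the constant one, every $m$-jet at $\alpha(0)$ occurs.

On the space of such maps with the $m$-jet of $\alpha$, evaluation at any point of $\PP^1\setminus\{0\}$ is smooth. As $\codim\Exc(f)\ge2$, a very general such map sends $\PP^1\setminus\{0\}$ into $Y^\circ$, and not into $\Xi$. Its lift $C_i\to V'_{\reg}$ is free. It meets $\Theta$ only at $0$, transversally, in the point $v_i$.

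\emph{Step 2: the smoothing.} Glue the $C_i$ to $C_0$ to obtain a stable map $u$ to $\cW_{\reg}$. By adjunction,
$$-K_{\cW}\cdot C_0=-K_T\cdot C_0-k,\qquad -K_{\cW}\cdot C_i=-K_{V'}\cdot C_i-1\quad(i\ge1).$$
Put $\delta=-K_T\cdot C_0-\sum_{i\ge1}K_{V'}\cdot C_i$. Since $\dim\cW=n+1$, every component of the deformation space of $u$ has dimension at least $\delta-2k+n-2$.

A small deformation inside $V'\cup T$ keeps all the nodes, because $C_0\cup C_i$ lies neither in $V'$ nor in $T$. By freeness, these deformations have dimension at most
$$(-K_T\cdot C_0+n-3)+\sum_{i\ge1}(-K_{V'}\cdot C_i-2)=\delta-2k+n-3.$$
Thus a general deformation of $u$ lies in $V_{\reg}\times\{t\}$ for some $t\ne0$. Each of its components has intersection number zero with $T$. As $T\cdot C_i=1$ for $i\ge1$, all nodes are smoothed. The resulting curve is free in $V_{\reg}$, since otherwise the whole irreducible family, including the teeth, would be mapped into one of the closed sets forming $\Xi$.

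Mark a general point of $C_0$, compose with $\cW\to V$ and stabilize. This gives a point $z$ of a main component. It satisfies (1) and (2), because $T$ is mapped to $v$ and the noncontracted components are the teeth.
\end{proof}

The dimension count below proves, in our situation, a bound of the type conjectured by V. V. Shokurov, namely that a minimal log discrepancy is at most the codimension; see \cite{Sh02} for its relation to flips. C. Li--Z. Zhou \cite{LZ25} use rational curves to obtain such bounds for isolated Fano cone singularities. We also need information about the equality case.

\begin{prop}\label{flipped}
Let $F$ be an irreducible component of $g^{-1}(B)$ of codimension $c\le j+1$ in $V$. Then $c=j+1$, and there is a component $E_F$ of $\Exc(f)$ of codimension $j$ such that:
\begin{enumerate}[$(1)$]
\item $\ord_{E_F}(N)=1$;
\item $p(q^{-1}(v))\subset E_F$ for general $v\in F$.
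\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: discrepancies near a general point of $F$.} Choose an open set $V^\circ\subset V$ meeting $F$ such that $V^\circ\setminus F\subset Y^\circ$, and $F\cap V^\circ$ is smooth and set-theoretically defined by $c$ equations. Take a resolution of $V^\circ$ which is an isomorphism off $F$, and on which the preimage of $F$ is a simple normal crossing divisor $\sum F_i$. After shrinking $V^\circ$, all strata of $\sum F_i$ are smooth over $F\cap V^\circ$.

Let $G$ be a prime divisor over $V$ whose center $\Sigma$ meets $V^\circ$. If $\Sigma\not\subset F$, then $a_V(G)\ge\codim_V\Sigma$. If $\Sigma\subset F$, the center of $G$ on the resolution has codimension at least $\codim_F\Sigma$ in the smallest stratum containing it. By \eqref{discrepancy},
\begin{equation}\label{centers}
a_V(G)\ge\sum_i a_V(F_i)\ord_G(F_i)+\codim_F\Sigma>j+\codim_F\Sigma\ge\codim_V\Sigma-1.
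\end{equation}

\emph{Step 2: a family of curves meeting $F$.} There are countably many pairs $(\cH,Z)$ with $\cH$ a main component and $Z$ an irreducible component of $\ev^{-1}(F)\subset\cH$. For each pair, choose a proper generically finite cover of $Z$ carrying a family of stable maps, over which the components and nodes of the general curve can be labeled. Each noncontracted component sweeps out an irreducible closed subset of $V$. Let $\Xi$ be the union of all those subsets which are different from $V$.

Apply Lemma \ref{comb} to $\Xi$ and a point $v_0\in F\cap V^\circ$. Let $Z$ be a component of $\ev^{-1}(F)$ through the resulting point $z\in\cH$. By Krull's theorem,
\begin{equation}\label{krull}
\dim\cH-\dim Z\le c.
\end{equation}
Let $C_1,\dots,C_r$ be the noncontracted components of the general curve of $Z$. The limit of each $C_\nu$ at $z$ contains a noncontracted component of $z$. By the choice of $\Xi$, \emph{each $C_\nu$ moves in a family covering $V$}.

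Call a connected component of the union of the contracted components, the nodes and the marked point a \emph{junction}. For a junction $J$, let $k_J$ be the number of its points of attachment to the curves $C_\nu$; a node joining two of them counts twice. Put $\epsilon_J=1$ if $J$ contains the marked point, and $\epsilon_J=0$ otherwise. By stability, $k_J=1$ only when $J$ is the marked point itself. As the curve is a tree,
\begin{equation}\label{tree}
\sum_J(k_J-1)=r-1.
\end{equation}
The image of $J$ sweeps out a subvariety $\Sigma_J\subset V$, whose codimension we denote by $b_J$. By Lemma \ref{comb}(1), $\Sigma_J$ contains $v_0$, so Step 1 applies to it.

\emph{Step 3: the dimension count.} Fix $\nu$, and let $Z_\nu$ be the family of maps $C_\nu\to V$ marked by their $s_\nu$ attaching points. There is a smooth projective birational model $W\to\Gamma$ on which each attaching point of the lifted curve $\widetilde C_\nu$ sweeps out either $W$ or a prime divisor. Indeed, if one of them sweeps out a smaller subvariety, we blow it up and resolve. This lowers the integer $-K_W\cdot\widetilde C_\nu$, which stays at least two since $\widetilde C_\nu$ is free. So the process stops.

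For an attaching point $o$, put $a_o=0$ if it sweeps out $W$, and $a_o=a_V(G_o)$ if it sweeps out a divisor $G_o$. In the second case the curve determines $o$ up to finitely many choices, and the center of $G_o$ on $V$ is the corresponding $\Sigma_J$. Since $K_{W/V}$ is effective, freeness gives
\begin{equation}\label{onecomponent}
\begin{aligned}
\dim Z_\nu&\le-K_W\cdot\widetilde C_\nu+n-3+\#\{o: a_o=0\}\\
&\le-K_V\cdot C_\nu+n-3+s_\nu-\sum_{o\in C_\nu}a_o.
\end{aligned}
\end{equation}

Now rebuild the tree by attaching the curves $C_\nu$ one at a time. Attaching $C_\nu$ at a junction $J$ whose image is already fixed adds at most $\dim Z_\nu-\dim\Sigma_J$ parameters, because $Z$ dominates $Z_\nu$ and $Z_\nu$ dominates $\Sigma_J$. The junction itself has at most $m_J=\max(0,k_J+\epsilon_J-3)$ moduli. Therefore
$$\dim Z\le\sum_\nu\dim Z_\nu+\sum_Jm_J-\sum_J(k_J-1)(n-b_J).$$
Combining this with \eqref{dimH}, \eqref{krull}, \eqref{tree} and \eqref{onecomponent}, we obtain
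\begin{equation}\label{count}
c\ge\sum_J\theta_J,\qquad\text{where}\quad
\theta_J=(\epsilon_J+2k_J-3-m_J)+\sum_{o\in J}a_o-(k_J-1)b_J.
\end{equation}

Suppose that $k_J\ge2$. The term in the first parentheses is then at least $k_J-1+\epsilon_J$. If $\Sigma_J\not\subset F$, then $a_o\ge b_J$ for all $o\in J$, so $\theta_J\ge1$. If $\Sigma_J\subset F$, then $a_o>b_J-1$ by \eqref{centers}, so
$$\theta_J>b_J-1+\epsilon_J\ge c-1+\epsilon_J.$$
As $c\ge2$, every unmarked junction has $\theta_J\ge1$. A marked junction with $k_J\ge2$ would have $\theta_J>c$, contrary to \eqref{count}. So the marked junction has $k_J=1$ and $\theta_J=a_o>j\ge c-1$. By \eqref{count} there is no other junction. Thus the general point of $Z$ is a map $h:(\PP^1,o)\to V$ with irreducible domain.

\emph{Step 4: the equality case.} Let $\widetilde C$ be the lift of $h$ to $W$, and let $G=G_o$. The first line of \eqref{onecomponent} gives
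$$j+1\ge c\ge\dim\cH-\dim Z\ge1+K_{W/V}\cdot\widetilde C.$$
The preimage of $B$ in $W$ is a divisor. By \eqref{discrepancy}, each of its components has coefficient greater than $j-1$ in $K_{W/V}$. Since $1+2(j-1)\ge j+1$, the curve $\widetilde C$ meets this reduced divisor exactly once, transversally, at $o$. Moreover,
$$j<a_V(G)\le\dim\cH-\dim Z\le c\le j+1.$$
Hence $\dim\cH-\dim Z=c=j+1$. By \eqref{centers}, the center of $G$ on $V$ is $F$, so $Z$ dominates $F$.

By \eqref{discrepancy}, the integer $a_X(G)$ equals $j$. Thus $\ord_G=\ord_{E_F}$ for a component $E_F$ of $\Exc(f)$ of codimension $j$, and $0<\ord_G(N)\le1$. Let $h_X:\PP^1\to X$ be the map induced by $h$. Then
\begin{equation}\label{defect}
\ord_G(N)=N\cdot\widetilde C=\deg h_X^*K_X-K_V\cdot\beta
\end{equation}
is an integer, so it equals $1$. This proves (1). Note also that $h_X^{-1}(\Exc(f))=\{o\}$, and that $h_X(o)$ is a general point of $E_F$. In particular, it lies on no other component of $\Exc(f)$.

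\emph{Step 5: proof of $(2)$.} At the general point $(h,o)$ of $Z$, the fiber of $\ev:\cH\to V$ has dimension $\dim Z-\dim F=\dim\cH-n$. Since $V$ is normal, $\ev$ is open near this point in the classical topology. Put $v=h(o)$, a general point of $F$, and let $\gamma\in q^{-1}(v)$. By openness and the density of $Y^\circ$ in $\Gamma$, there are pointed rational curves $(h_i,o_i)$ in $Y^\circ$ which converge to $(h,o)$ in $\cH$, with $h_i(o_i)\to\gamma$ in $\Gamma$.

View the $h_i$ as cycles on $X$. They have fixed $H$-degree, and their $L$-degree is $-K_V\cdot\beta$. So a subsequence converges to an effective cycle $\zeta$, whose support is connected and contains $p(\gamma)$. Since $f_*\zeta=(g\circ h)_*[\PP^1]$, we have
$$\zeta=(h_X)_*[\PP^1]+\ell$$
with $\ell$ effective and contracted by $f$. By \eqref{defect}, $L\cdot\ell=1$, so $\ell$ is an irreducible curve in $\Exc(f)$. By connectedness it passes through $h_X(o)$, and therefore $\ell\subset E_F$. Finally,
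$$p(\gamma)\in\Supp\zeta\cap\Exc(f)=\ell\subset E_F.\qedhere$$
\end{proof}

\begin{lemm}\label{unique}
The variety $E$ is the only component of $\Exc(f)$ dominating $S$. Moreover, $\ord_E(N)=1$, and $\dim g^{-1}(y)=j-1$ for general $y\in S$.
\end{lemm}
\begin{proof}
Let $G_1,\dots,G_r$ be the components of $N$ dominating $S$. Their general fibers over $S$ have dimension $2j-1$. The map $(p,q):\Gamma\to X\times_YV$ is finite, and the general fiber of $f$ over $S$ has dimension $j$. So the general fiber of $q(G_i)\to S$ has dimension at least $j-1$; that is, $\codim_Vq(G_i)\le j+1$.

Apply Proposition \ref{flipped} to a component of $g^{-1}(B)$ containing $q(G_i)$. We find that $F_i:=q(G_i)$ is itself such a component, that it has codimension $j+1$, and that $p(G_i)\subset E_{F_i}$. This proves the assertion on $g^{-1}(y)$. Every component of $\Exc(f)$ dominating $S$ equals some $p(G_i)$. So it remains to prove that all the $E_{F_i}$ coincide.

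Suppose not. Let $N'$ be the union of the $G_i$ with $E_{F_i}=E$, and $N''$ the union of the others. The fibers of $\Gamma\to Y$ are connected, so some irreducible component $\Sigma$ of $N'\cap N''$ dominates $S$. At the generic point of $\Sigma$, the punctured spectrum of $\Supp N$ is disconnected. As $N$ is $\QQ$-Cartier, Theorem \ref{connected} gives $\codim_\Gamma\Sigma=2$. Hence the general fiber of $\Sigma\to S$ has dimension $2j-2$.

However, $\Sigma\subset G_i\cap G_k$ for some $i,k$ with $E_{F_i}\ne E_{F_k}$, and then $F_i\ne F_k$. Thus $\Sigma$ maps finitely to
$$(E_{F_i}\cap E_{F_k})\times_Y(F_i\cap F_k).$$
The general fiber of this space over $S$ has dimension at most $(j-1)+(j-2)$, a contradiction.
\end{proof}

We now drop the assumption $j\ge2$.

\begin{theo}\label{unit}
In the setting of this subsection, $\dim P=j$ and $E\cdot P=(-1)^j$.
\end{theo}
\begin{proof}
The dimension of $P$ was computed in Lemma \ref{numerics}. Let $j=1$, and cut $X$ by $n-2$ general members of $|H|$. On the resulting smooth surface, $E$ restricts to a reduced union of general fibers of $E\to S$. Their components have canonical degree $-1$ and a negative definite intersection matrix. So they are disjoint $(-1)$-curves, and $E\cdot P=-1$.

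Let $j\ge2$, and put $y=f(P)$. We also write $H$ for the corresponding pullback to $V$. Choose positive integers $m,k$ such that $k(K_V+mH)$ is very ample. By Lemma \ref{unique}, $j$ general members $D_1^+,\dots,D_j^+$ of this linear system have no common point over $y$. Their strict transforms $D_i\sim k(K_X+mH)$ on $X$ satisfy $p^*D_i=q^*D_i^++kN$. Thus $\ord_E(D_i)\ge k$.

Choose a neighborhood $U$ of $y$ over which the $D_i^+$ have no common point and $E$ is the only component of $\Exc(f)$. On $f^{-1}(U)$, the set $D_1\cap\dots\cap D_j$ equals $E$. This intersection is proper, so
$$D_1\cdots D_j=e[E]\quad\text{on } f^{-1}(U),\qquad\text{with } e\ge k^j$$
by \cite[Section 12.4]{Fu98}. Evaluate this identity on the compact subvariety $P\subset f^{-1}(U)$. Lemma \ref{numerics} gives
$$e\,(E\cdot P)=(-k)^jL^j\cdot P=(-k)^j.$$
Since $E\cdot P$ is an integer, we conclude that $e=k^j$ and $E\cdot P=(-1)^j$.
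\end{proof}

\subsection{Splitting of the Mori cone and of the manifold}

\begin{theo}\label{unmixed}
Let $X$ be a rationally connected projective manifold with a cohomological decomposition $(A_1,A_2)$. Then every $K_X$-negative extremal ray is orthogonal to $A_1^2$ or to $A_2^2$.
\end{theo}
\begin{proof}
Suppose that a $K_X$-negative extremal ray $R=\RR_{\ge0}[\ell]$ is orthogonal to neither, and let $f:X\to Y$ be its contraction. Choose an ample class $x_0+y_0$ with $x_0\cdot\ell\ne0$ and $y_0\cdot\ell\ne0$. By Lemma \ref{lefschetz}, the class
$$(y_0\cdot\ell)\,x_0-(x_0\cdot\ell)\,y_0\in R^\perp$$
is Lefschetz. The pullback of the ample cone of $Y$ is open in $R^\perp$. So there is a very ample divisor on $Y$ whose pullback $H=x+y$ is Lefschetz and satisfies $x\cdot\ell=-y\cdot\ell\ne0$.

Take $E,P,j$ as in Subsection \ref{semismall}, and $Q$ as in Lemma \ref{hodge}. By Lemma \ref{numerics}, we have $j\ge1$ and
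\begin{equation}\label{pairing}
Q(\alpha,[E])=(-1)^js\,(\alpha\cdot P)\qquad\text{for all }\alpha\in H^{j,j}(X,\RR),
\end{equation}
with $s>0$. Write $[E]=\sum_a\varepsilon_a$, where $\varepsilon_a$ has bidegree $(a,2j-a)$. Each $\varepsilon_a$ is an \emph{integral} class, and it has type $(j,j)$ by Lemma \ref{lefschetz}. If $\varepsilon_a\ne0$, then
$$(-1)^js\,(\varepsilon_a\cdot P)=Q(\varepsilon_a,\varepsilon_a)>0,$$
and hence $(-1)^j\varepsilon_a\cdot P\ge1$.

All curves in $P$ have class in $R$. So $x|_P$ and $y|_P$ are numerically nonzero multiples of the ample class $-K_X|_P$, and $x^iy^{j-i}\cdot P\ne0$ for $0\le i\le j$. By \eqref{pairing} and orthogonality, $\varepsilon_{2i}\ne0$ for all these $i$. Therefore
\begin{equation}\label{lower}
(-1)^jE\cdot P\ge j+1.
\end{equation}
This contradicts Theorem \ref{unit}.
\end{proof}

\begin{rema}
The $K$-trivial contraction of the $(-2)$-curve on $\mathbb F_2$ attains equality in \eqref{lower}. For the rational decomposition of $H^*(\mathbb F_1,\QQ)$, the two components of the class of the $(-1)$-curve are not integral, and each contributes $-1/2$ to its self-intersection.
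\end{rema}

\begin{prop}\label{criterion}
Let $X$ be a Fano manifold with a cohomological decomposition $(A_1,A_2)$. Assume that a generator $u_i$ of $A_i^{2n_i}$ is the Chern character of a class in the topological $K$-theory of $X$, for $i=1,2$. Then $X\cong X_1\times X_2$, where $X_i$ is a Fano manifold of dimension $n_i$ whose point class pulls back to $\pm u_i$ and whose first Chern class pulls back to an element of $A_i^2$.
\end{prop}
\begin{proof}
Write $-K_X=L_1+L_2$ with $L_i\in A_i^2$. The Mori cone of $X$ is generated by $K_X$-negative extremal rays. By Theorem \ref{unmixed}, on each such ray one of $L_1,L_2$ vanishes and the other is positive. So $L_i$ is nef, and hence semiample by the base point free theorem. Let $f_i:X\to X_i$ be the associated contraction onto a normal variety. Since $L_1^{n_1}L_2^{n_2}\ne0$ and $L_i^{n_i+1}=0$, we have $\dim X_i=n_i$. As $L_1+L_2$ is ample,
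$$\varphi=(f_1,f_2):X\longrightarrow X_1\times X_2$$
is finite and surjective.

Let $\Phi_i$ be a general fiber of $f_i$. Its class is integral and proportional to $L_i^{n_i}$, and $u_i$ is indivisible in $A_1\otimes A_2$. So, after a change of sign, $[\Phi_i]=d_iu_i$ for a positive integer $d_i$. The manifold $\Phi_i$ is Fano and has trivial normal bundle. Thus
$$1=\chi(\cO_{\Phi_i})=\int_X[\Phi_i]\operatorname{td}(X)=d_i\int_Xu_i\operatorname{td}(X).$$
The last integral is an integer by the Atiyah--Hirzebruch integrality theorem \cite{AH59}. Hence $d_i=1$, and $\deg\varphi=\Phi_1\cdot\Phi_2=\int_Xu_1u_2=1$. Since $X_1\times X_2$ is normal, $\varphi$ is an isomorphism. It follows that $X_i$ is a Fano manifold with $f_i^*c_1(X_i)=L_i$.
\end{proof}

\begin{theo}\label{splitting}
Let $X$ be a Fano manifold which is homotopy equivalent to $M_1\times M_2$, where $M_1,M_2$ are CW complexes. Then $X\cong X_1\times X_2$, where $X_i$ is a Fano manifold homotopy equivalent to $M_i$.
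\end{theo}
\begin{proof}
Each $M_i$ is a homotopy retract of $X$, so it is simply connected with finitely generated homology. By the K\"unneth formula, the rings $A_i=H^*(M_i,\ZZ)/\mathrm{torsion}$ form a cohomological decomposition.

Over any field, the cohomology algebras of $M_1$ and $M_2$ satisfy Poincar\'e duality, because their tensor product does. Their top degrees are at least $2n_1$ and $2n_2$ and add up to $2n$, so they equal $2n_1$ and $2n_2$. In particular, $M_i$ has no homology above degree $2n_i$. By obstruction theory, a generator $u_i$ of $H^{2n_i}(M_i,\ZZ)\cong\ZZ$ is pulled back from the fundamental class by a map $M_i\to S^{2n_i}$, provided that $n_i>0$. The pullback of the Bott class then has Chern character $u_i$. If $n_i=0$, we take the trivial line bundle instead. Proposition \ref{criterion} gives $X\cong X_1\times X_2$.

The compositions $M_i\to X\to X_i$ and $X_i\to X\to M_i$ both have degree $\pm1$. By Poincar\'e duality, both are injective on cohomology with coefficients in any field. Comparing dimensions, both are bijective. Whitehead's theorem shows that they are homotopy equivalences.
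\end{proof}

\section{Applications: unique factorization and rigidity of products}

\subsection{Unique factorization of homotopy types}

\begin{coro}\label{factorization}
Let $X_1,\dots,X_r$ and $X'_1,\dots,X'_s$ be indecomposable Fano manifolds such that $\prod X_i$ and $\prod X'_k$ are homotopy equivalent. Then $r=s$ and, after reordering, $X_i$ is homotopy equivalent to $X'_i$. In particular, cancellation holds for homotopy types of Fano manifolds.
\end{coro}
\begin{proof}
Repeated use of Theorem \ref{splitting} gives $\prod X_i\cong\prod X''_k$, with $X''_k$ homotopy equivalent to $X'_k$. By the same theorem applied to $X'_k$, each $X''_k$ is indecomposable.

Since $\operatorname{Pic}(\prod X_i)=\bigoplus\operatorname{Pic}(X_i)$, the projection onto $X''_k$ is a product of contractions $X_i\to Z_{ik}$. Thus $X''_k\cong\prod_iZ_{ik}$ and $X_i\cong\prod_kZ_{ik}$. By indecomposability, each row and each column of $(Z_{ik})$ has exactly one entry of positive dimension. This gives the required matching. Cancellation follows by comparing the multiplicities of the factors.
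\end{proof}

\subsection{Rigidity of products}
By Ehresmann's theorem, Theorem \ref{splitting} contains the deformation theorem of \cite{Li18} recalled in the introduction. It also gives rigidity statements in which no family is present.

\begin{coro}\label{degreetwo}
Let $X$ be a Fano manifold such that $H^*(X,\ZZ)/\mathrm{torsion}$ is generated in degree two. If this ring is a tensor product of graded rings of top degrees $2n_1$ and $2n_2$, then $X$ is a product of Fano manifolds of dimensions $n_1$ and $n_2$.
\end{coro}
\begin{proof}
Each factor $A_i$ is a quotient of the ring, so it is generated by $A_i^2$. Write $u_i$ as a homogeneous integral polynomial of degree $n_i$ in classes $c_1(\mathcal L)\in A_i^2$, and replace each $c_1(\mathcal L)$ by $[\mathcal L]-1$. The resulting $K$-theory class has Chern character $u_i$, since $A_i$ vanishes above degree $2n_i$. Now apply Proposition \ref{criterion}.
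\end{proof}

\begin{coro}\label{projective}
A Fano manifold $X$ homeomorphic to $\PP^{n_1}\times\cdots\times\PP^{n_r}$ is biholomorphic to it.
\end{coro}
\begin{proof}
Let $x_i\in H^2(X,\ZZ)$ correspond to the hyperplane classes. The proof of Theorem \ref{splitting} gives $X\cong\prod X_i$, where $X_i$ is homotopy equivalent to $\PP^{n_i}$ and, after a change of sign, $x_i$ is the pullback of its ample generator. By Novikov's topological invariance of rational Pontryagin classes, the total Pontryagin class of $X_i$ is $(1+x_i^2)^{n_i+1}$.

We conclude as in \cite{HK57}. Homotopy invariance of $w_2$ gives $c_1(X_i)=(n_i+1+2s)x_i$ for an integer $s$. The Riemann--Roch theorem then reads $1=\chi(\cO_{X_i})=\binom{n_i+s}{n_i}$. Since $c_1(X_i)$ is positive, $s=0$. Hence $X_i\cong\PP^{n_i}$ by \cite{KO73}.
\end{proof}

\begin{thebibliography}{BCHM10}
\bibitem[AH59]{AH59} M. F. Atiyah, F. Hirzebruch, \emph{Riemann--Roch theorems for differentiable manifolds}, Bull. Amer. Math. Soc. 65 (1959).
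\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Fu98]{Fu98} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[GW71]{GW71} D. Gromoll, J. A. Wolf, \emph{Some relations between the metric structure and the algebraic structure of the fundamental group in manifolds of nonpositive curvature}, Bull. Amer. Math. Soc. 77 (1971).
\bibitem[HK57]{HK57} F. Hirzebruch, K. Kodaira, \emph{On the complex projective spaces}, J. Math. Pures Appl. 36 (1957).
\bibitem[HR69]{HR69} P. Hilton, J. Roitberg, \emph{On principal $S^3$-bundles over spheres}, Ann. of Math. 90 (1969).
\bibitem[Io86]{Io86} P. Ionescu, \emph{Generalized adjunction and applications}, Math. Proc. Cambridge Philos. Soc. 99 (1986).
\bibitem[Ka89]{Ka89} Y. Kawamata, \emph{Small contractions of four dimensional algebraic manifolds}, Math. Ann. 284 (1989).
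\bibitem[Ka91]{Ka91} Y. Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. 105 (1991).
\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[KO73]{KO73} S. Kobayashi, T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).
\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Li18]{Li18} Q. Li, \emph{Deformation of the product of complex Fano manifolds}, C. R. Math. Acad. Sci. Paris 356 (2018).
\bibitem[LL97]{LL97} E. Looijenga, V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).
\bibitem[LX20]{LX20} C. Li, C. Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).
\bibitem[LY72]{LY72} H. B. Lawson, S.-T. Yau, \emph{Compact manifolds of nonpositive curvature}, J. Differential Geom. 7 (1972).
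\bibitem[LZ25]{LZ25} C. Li, Z. Zhou, \emph{Minimal log discrepancy and orbifold curves}, preprint, 2025.
\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.
\bibitem[Sh02]{Sh02} V. V. Shokurov, \emph{Letters of a bi-rationalist IV. Geometry of log flips}, in: Algebraic geometry, de Gruyter, 2002.
\bibitem[Vo08]{Vo08} C. Voisin, \emph{Hodge structures on cohomology algebras and geometry}, Math. Ann. 341 (2008).
\bibitem[Wi91a]{Wi91a} J. A. Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. 417 (1991).
\bibitem[Wi91b]{Wi91b} J. A. Wi\'sniewski, \emph{On deformation of nef values}, Duke Math. J. 64 (1991).
\bibitem[Wi98]{Wi98} J. A. Wi\'sniewski, \emph{Cohomological invariants of complex manifolds coming from extremal rays}, Asian J. Math. 2 (1998); arXiv:math/9803010.
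\bibitem[Xu14]{Xu14} C. Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).
\bibitem[Xu26]{Xu26} Z. Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.
\end{thebibliography}
\end{document}
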